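\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\TrB}{\mathrm{Tr}^{\mathrm{Br}}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{The localized Abbes--Saito formula\\ on the wild locus and for nearby cycles}
\author{Claude}
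\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Abbes--Saito formula expresses the characteristic class of an $\ell$-adic sheaf through the Swan class of Kato and Saito. Tsushima localized it on the boundary, assuming resolution of singularities, and conjectured that it localizes on the wild locus alone. We prove this conjecture in every rank and dimension, without resolution. We then localize the formula in a degenerating family, in equal or mixed characteristic, by computing the characteristic class of the nearby cycles along any closed subset of the special fibre. For a point, this gives the Euler characteristic of a Milnor fibre with arbitrarily ramified coefficients.
\end{abstract}

\section{Introduction}

By the formula of Grothendieck, Ogg and Shafarevich, the Euler characteristic of an $\ell$-adic sheaf on a curve is governed by its Swan conductors. Kato and Saito \cite{KS} extended this formula to all dimensions by means of a $0$-cycle class, the Swan class. Abbes and Saito \cite{AS} lifted it to an identity for the characteristic class, under a hypothesis on the ramification. For a smooth sheaf $\cF$ on a dense open subscheme $j:U\to X$ of a smooth variety, Tsushima \cite[Theorem 4.1]{Ts} proved the localized version
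\begin{equation}\label{eq:old}
C^{00}_{X\setminus U}(j_!\cF)=-\cl\,\Sw^{\rm naive}(\cF)\quad\text{in }H^0_{X\setminus U}(X,\cK_X),
\end{equation}
assuming strong resolution of singularities. In this paper we sharpen the localization in two ways.

First, we remove the tame part of the boundary from the support. Suppose that outside a closed subset $S$ the boundary has simple normal crossings and $\cF$ is tame. Tsushima defined a logarithmic localized characteristic class supported on $S$, and conjectured that the Swan class computes it \cite[Remark 4.2]{Ts}. We lift the Swan class canonically to a class $\Sw_S(\cF)$ on $S$ (Definition \ref{def:sw}) and prove
\[
C_S^{\log,00}(j_!\cF)=-\cl\,\Sw_S(\cF)\quad\text{in }H^0_S(X,\cK_X)
\]
in Theorem \ref{thm:A} and Corollary \ref{cor:A}. The base field is any perfect field, and there is no hypothesis on the rank, on the ramification along $S$, or on resolution. The case $S=X\setminus U$ is \eqref{eq:old}. The compatibility conjectured in \cite[Remark 3.12]{Ts} follows as well.

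Second, we let $X$ degenerate over a complete discrete valuation ring with algebraically closed residue field. On a semistable alteration $\pi:Y\to X$ the Swan class extends to a $1$-cycle class $\Sw_Y(\cF)$. Let $Z$ be any closed subset of the special fibre, and let $Y_Z$ be the reduced vertical divisor over it. Theorem \ref{thm:B} states that
\[
C\bigl((R\Psi j_!\cF)|_Z\bigr)-\mathrm{rk}(\cF)\,C\bigl((R\Psi j_!E)|_Z\bigr)=-\cl\,\pi_*\bigl(Y_Z\cdot\Sw_Y(\cF)\bigr).
\]
For the whole special fibre this is the specialization of the Abbes--Saito formula. For a point it computes the Euler characteristic of a stalk of the nearby cycles (Corollary \ref{cor:B}).

The first formula was known for clean sheaves of rank one \cite{Ts2}. Hu \cite{Hu} computed the logarithmic class by Chern classes for clean isoclinic sheaves. The characteristic class is compared with the characteristic cycle in \cite{YZ,SXY}, and a version of that comparison with support on the whole boundary is conjectured in \cite{BXY}. Formulas of the second kind are due to Kato \cite{K} and Huber \cite{Hub} in relative dimension one. In higher dimension, the logarithmic trace formula of \cite{KS1} concerns the whole special fibre. The trace formulas of \cite{M,OL} for rigid spaces exclude fixed points on the boundary, and such points are what the Swan class measures.

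The use of log products and alterations comes from \cite{KS,AS}. The passage between the constant sheaf and $\cF$ by Brauer theory is due to Grothendieck and Deligne \cite{I1}. Our main tool is an acyclicity statement on one chart of the log blow-up (Lemmas \ref{lem:acyc} and \ref{lem:acyc2}). It is a variant of the lemma of Faltings and Pink used in \cite[Lemma 2.2.4]{AS}. It needs no group action on the alteration, and this is why resolution can be avoided.

Both formulas have $E$-coefficients. In the second one, we prove that the cycle class of the right side is independent of $Y$; we do not prove this in the Chow group.

\begin{notation}
The field $k$ is perfect of characteristic exponent $p$, and $\ell\ne p$ is a prime. Schemes are separated and of finite type over the base. Let $E$ be a finite extension of $\mathbb Q_\ell$ with integer ring $\mathcal O$, and put $\La=\mathcal O/\ell^m$. A smooth $E$-sheaf $\cF$ is given with a lattice, whose reduction modulo $\ell^m$ is $\cF_m$. Its rank is $r$, and $\TrB$ is the Brauer trace on its reduction modulo the maximal ideal. A $p$-element is an element of $p$-power order.

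We write $\cK_T$ for the dualizing complex and $H_{2a}(T)=H^{-2a}(T,\cK_T(-a))$. Thus $H_0(S)=H^0_S(X,\cK_X)$. For $E$-coefficients we take $E\otimes\varprojlim_m$. If $\dim T\le a$, then $H_{2a}(T)$ is free on the $a$-dimensional components. Cycle classes commute with refined Gysin maps between smooth schemes \cite[Lemma 2.1.2]{KS}. Numbers in \cite{Ts} refer to the arXiv version.
\end{notation}

\section{Review of log products and of the logarithmic class}

\subsection{Log products and coverings}

Let $(D_i)$ be a finite family of effective Cartier divisors on $X$, with complement $U$. Let $t_i,t_i'$ be the pull-backs by $\pr_1,\pr_2$ of local equations of $D_i$. Define $P(X)\to X\times X$ by adjoining variables $u_i$ subject to
\[
t_i=u_it_i'.
\]
It is an open subscheme of the log blow-up $(X\times X)'$ of \cite[\S1.1]{KS}. The log product $L(X)\subset P(X)$ is the locus where all $u_i$ are invertible. The log diagonal $\delta:X\to L(X)$ is given by $u_i=1$. These constructions are functorial for maps under which each $D_i$ pulls back to an $\mathbb N$-linear combination of the given divisors.

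Let $U'\to U$ be a torsor under a finite group $G$, and put $Q^\circ=(U'\times U')/G$. This is a finite \'etale covering of $U\times U$. Its restriction to the diagonal is a disjoint union $\coprod_c\Delta_c$ over the conjugacy classes of $G$, where $\Delta_c$ is the image of the graph $\Gamma_\sigma$ of any $\sigma\in c$. The class $c=1$ gives a section $s:U\to Q^\circ$.

Assume $X$ normal and $U$ smooth. Let $q:Q\to P(X)$ be the normalization in $Q^\circ$ of the closure of $U\times U$, and let $\iota:\tilde Q\to Q$ be the open part over $L(X)$. The section $s$ extends to $X\to\tilde Q$.

We use the following contraction principle \cite[Lemma 6]{Br}. Let the multiplicative monoid $\mathbf A^1$ act linearly on an affine space and preserve a closed subscheme $\mathbf P$. Let $i:\mathbf P^{\rm fix}\to\mathbf P$ be the fixed locus and $b:\mathbf P\to\mathbf P^{\rm fix}$ the action of $0$. Then
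\begin{equation}\label{eq:contr}
Ri^!\mathcal G\simeq Rb_!\mathcal G
\end{equation}
for every $\mathbf G_m$-equivariant constructible complex $\mathcal G$ on $\mathbf P$.

\begin{lemma}\label{lem:acyc}
Let $Y$ be smooth, let $B=\bigcup B_i$ be a divisor with simple normal crossings, and form $Q$ from a torsor on $Y\setminus B$ that is tame along $B$.

1. The map $q$ is \'etale along $s(Y)$.

2. If $T\subset Q$ is the inverse image of a closed subset of $Y\times B$, then $H^*_T(Q,\iota_!\cK_{\tilde Q})=0$.
\end{lemma}

\begin{proof}
By Abhyankar's lemma the torsor is, \'etale locally, induced from the covering that extracts $n$-th roots of the equations of the $B_i$, for some $n$ prime to $p$.

1. On the strict localization of $L(Y)$ at a point of the diagonal, the $u_i$ have $n$-th roots congruent to $1$. These roots define a section of $Q^\circ$ extending $s$. Its closure is a connected component of the normalization, and the assertion follows.

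2. By duality, it suffices to show that $R\iota_*\La$ has no compactly supported cohomology on the fibre of $Q$ over a geometric point $(x,y)$ with $y\in B$. Let $J_x$ and $J_y$ index the components through $x$ and $y$. The fibre is empty unless $J_y\subset J_x$. For a component that does not pass through the point in question, take the equation $1$.

Near $(x,y)$, the scheme $P(Y)$ is then the base change, along a smooth map $Y\times Y\to\mathbf A^{J_x}\times\mathbf A^{J_y}$, of the scheme $\mathbf P$ defined by the same equations. \'Etale locally, $Q^\circ$ comes from a covering of the open torus of $\mathbf P$ that is split by $n$-th roots of the coordinates. By smooth base change we may work with the corresponding complex $\mathcal G=q_*R\iota_*\La$ on $\mathbf P$, and with the fibre $\mathbf P_0$ over the origin.

Choose $a\in J_y$, and let $\lambda\in\mathbf A^1$ multiply $u_a$ and $t_a$ by $\lambda^n$. The action of $\mathbf G_m$ lifts to the covering, so $\mathcal G$ is equivariant. The fixed locus lies in $\{u_a=0\}$, so $Ri^!\mathcal G=0$. Hence $Rb_!\mathcal G=0$ by \eqref{eq:contr}. The relation $t_a=u_at_a'$ shows that $\mathbf P_0$ is a union of fibres of $b$. Therefore $R\Gamma_c(\mathbf P_0,\mathcal G)=0$.
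\end{proof}

\subsection{The logarithmic localized characteristic class}\label{ss:review}

Until the end of Section \ref{sec:A} we are in the following situation. The scheme $X$ is integral of dimension $d$, $j_V:V\to X$ is a smooth dense open subscheme, and $S=X\setminus V$. The $D_i$ are effective Cartier divisors on $X$, and the non-empty $D_i\cap V$ are the components of a divisor with simple normal crossings. We put $U=V\setminus\bigcup D_i$. The smooth $E$-sheaf $\cF$ on $U$ is tame along $V\setminus U$.

Put $\cH_0=\mathcal Hom(\pr_2^*\cF_m,\pr_1^*\cF_m)$ on $U\times U$, and $\tilde\cH=\tilde j_*\cH_0(d)[2d]$ for the inclusion $\tilde j:U\times U\to L(V)$. Let $X'$, $X'_S$, $X'_V$ be the inverse images in $(X\times X)'$ of the diagonals of $X$, $S$, $V$. We recall what we need from \cite[\S3.2]{Ts}.

\begin{itemize}
\item[(a)] There is a complex $\bar\cH'$ on $(X\times X)'$ that vanishes over $S\times X$. Its restriction to $P(V)$ is the extension by zero of $\tilde\cH$. The trace induces an evaluation map $\delta^*\bar\cH'\to j_{V!}\cK_V$.

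\item[(b)] The identity of $j_!\cF_m$ pulls back to a class $\eta\in H^0_{X'}(\bar\cH')$. Over $V\times V$, the group $H^i_{X'_V}(\bar\cH')$ is $\mathrm{Ext}^i(j_!\cF_m|_V,j_!\cF_m|_V)$, so it vanishes for $i<0$. The restriction of $\eta$ is the image of $1\cup[\delta V]\in H^0_{\delta V}(\tilde\cH)$, where $1$ is the section of $\tilde j_*\cH_0$ on $\delta V$ that extends the identity. See Lemma 3.7 and the proof of Lemma 3.9 there.

\item[(c)] Let $g'$ be the inclusion of the complement of $X'$. The image of $\eta$ in $H^0_{X'}(\bar\cH'\otimes Rg'_*\La)$ has a unique lift to $H^0_{X'_S}(\bar\cH'\otimes Rg'_*\La)$ (Lemmas 3.8 and 3.9). Pull-back by $\delta$ and evaluation send this lift to
\[
C^{\log,0}_{S,!}(j_!\cF_m)\in H^0_S(X,j_{V!}\cK_V\otimes\delta^*Rg'_*\La).
\]
\end{itemize}

For smooth $X$, Tsushima identifies $H^0_S(X,\cK_X\otimes\delta^*Rg'_*\La)$ with $H_0(S)$ (Lemma 3.10). The class $C_S^{\log,00}(j_!\cF_m)\in H_0(S)$ is the image of $C^{\log,0}_{S,!}(j_!\cF_m)-r\,C^{\log,0}_{S,!}(j_!\La)$. If the family $(D_i)$ is empty, it is the class in \eqref{eq:old}.

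\section{Swan class with support on the wild locus}

\subsection{Cycles on an alteration}

Let $X_0$ be the normalized blow-up of $X$ along $S$, with exceptional divisor $S_0$. We equip $X_0$ with the family consisting of $S_0$ and the pull-backs of the $D_i$, and we let $A$ be the sum of this family. The support of $A$ is $X_0\setminus U$.

Let $U'\to U$ be a connected Galois covering with group $G$, tame along $V\setminus U$, and form $Q_X\to P(X_0)$. Let $\Sigma\subset Q_X$ be the union of $q^{-1}(\delta V)$ and the inverse image of the diagonal of $S$ in $X\times X$. It is closed. By Lemma \ref{lem:acyc}.1, $s(V)$ is open in $\Sigma$. So
\[
\Sigma_0=\Sigma\setminus s(V)
\]
is closed, and $s^{-1}(\Sigma_0)=S_0$.

We call an alteration $\pi:Y\to X_0$ \emph{good} if $Y$ is smooth and connected, $W=\pi^{-1}(U)$ is the complement of a divisor $B=\bigcup B_i$ with simple normal crossings, and $U'\times_UW$ is tame along $B$. By \cite[Theorem 4.1]{dJ}, any finitely many alterations are dominated by a good one. We write $N$ for the degree of $\pi$, and use the letter $\pi$ also for $Y\to X$.

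Form $Q_Y\supset\tilde Q_Y$ from $U'\times_UW$. There is a natural map $Q_Y\to Q_X$. Let $M\subset\tilde Q_Y$ be the locus where $q$ is \'etale. It is smooth and contains $s(Y)$.

Let $\Theta\subset P(Y)$ be the inverse image of the diagonal in the scheme $P(X_0)$ formed with the single divisor $A$. Write $\pi^*A=\sum e_iB_i$, where all $e_i>0$. Locally on $\Theta$ we have
\begin{equation}\label{eq:theta}
(v/v')\prod_iu_i^{e_i}=1,
\end{equation}
where $v,v'$ are pull-backs of units on $Y$, and near the diagonal they come from the same unit. Hence $\Theta\subset L(Y)$. Let $\Theta_0\subset\tilde Q_Y$ be the intersection of the inverse images of $\Theta$ and $\Sigma_0$. It is closed in $Q_Y$, and $s^{-1}(\Theta_0)\subset\pi^{-1}(S)$.

Choose a $d$-cycle $\zeta$ on $W\times_UW$ representing $(\pi\times\pi)^![\Delta_U]$. For a conjugacy class $c$, let $\zeta_c$ be the part of $q^*\zeta$ that lies over $\Delta_c$. If $c\ne1$, its closure $\bar\zeta_c$ lies in $\Theta_0$. Restricting to $M$, we put
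\[
z_Y(c)=s^![\bar\zeta_c]\in CH_0(\pi^{-1}S).
\]

The next two lemmas adapt arguments of \cite[\S\S3.2, 4.1]{KS}, keeping track of supports.

\begin{lemma}\label{lem:bdry}
Let $T\subset M$ be a subvariety of dimension $d$ that lies over $\Theta$ and over some $B_i$. Then $s^![T]=0$ in $CH_0(s^{-1}T)$.
\end{lemma}

\begin{proof}
The inverse image of $B_i$ in $L(Y)$ is smooth. It contains $\mathbf G_m\times B_i$ in codimension $d-1$, namely the locus over the diagonal where $u_j=1$ for $j\ne i$. So $s^![T]$ can be computed in two steps. We first intersect $T$ with the inverse image of $\mathbf G_m\times B_i$ and obtain a $1$-cycle. We then intersect with the principal divisor $u_i=1$ and keep the part on $s(B_i)$.

By \eqref{eq:theta}, $u_i^{e_i}=1$ on the support of the $1$-cycle. Each of its curves therefore misses the divisor or is contained in it. In both cases the intersection class is zero.
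\end{proof}

\begin{lemma}\label{lem:tame}
If $\sigma\in G$ is not a $p$-element, then for every sufficiently large good alteration, with $W\to U$ factoring through $g:W\to U'$, the closure of $(g\times g)^{-1}(\Gamma_\sigma)$ in $L(Y)$ misses $\delta(Y)$.
\end{lemma}

\begin{proof}
Let $n\ne p$ be a prime dividing the order of $\sigma$. We take $Y$ to be defined over $k(\mu_n)$. Since only a neighbourhood of the diagonal matters, we may work over that field.

Put $T=U'/\langle\sigma\rangle$. The functions on $U'/\langle\sigma^n\rangle$ on which $\sigma$ acts by a fixed primitive $n$-th root of unity $\omega$ form a line bundle on $T$. Extend it to a line bundle on some $\bar T\supset T$ that is proper over $X$, and let $Y$ dominate $\bar T$.

Let $y\in Y$. A generator of the line bundle near the image of $y$ gives a function $h$ that is invertible on the part of $W$ near $y$. The ratio $\pr_1^*h/\pr_2^*h$ equals $\omega^{\pm1}$ on $(g\times g)^{-1}(\Gamma_\sigma)$. But $h$ is a unit times a Laurent monomial in the equations of the $B_i$. So the ratio is regular on $L(Y)$ near $\delta(y)$, and takes the value $1$ there.
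\end{proof}

\subsection{Definition of the Swan class}

\begin{proposition}\label{prop:indep}
Let $c\neq1$, and put $z(c)=N^{-1}\pi_*z_Y(c)\in CH_0(S)_{\mathbb Q}$.

1. The class $z(c)$ is independent of $\zeta$ and of $Y$.

2. It vanishes unless $c$ consists of $p$-elements.

3. If $U'$ is dominated by a covering with group $G_2$, also tame along $V\setminus U$, then $z(c)$ is the sum of the $z(c_2)$ over the classes $c_2$ of $G_2$ above $c$.
\end{proposition}

\begin{proof}
1. For two choices of $\zeta$, the closures $\bar\zeta_c$ are rationally equivalent on $\Theta_0$ up to cycles lying over $B$. Lemma \ref{lem:bdry} shows that $z_Y(c)$ is unchanged.

Let $h:Y_2\to Y$ be a map of good alterations. On neighbourhoods of the sections it induces a map $\tilde h:M_2\to M$ of smooth schemes. The class $\tilde h^![\bar\zeta_c]$ is supported on the set $\Theta_0$ of $Y_2$. Away from the boundary it is the class of the cycle $\zeta_c$ of $Y_2$. Lemma \ref{lem:bdry} gives
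\[
z_{Y_2}(c)=s^!\tilde h^![\bar\zeta_c]=h^!z_Y(c).
\]
We conclude by $h_*h^!=\deg h$.

2. Suppose that $W\to U$ factors through $g:W\to U'$. Then $\tilde Q_Y$ is a disjoint union of copies of $L(Y)$. On the copy containing $s(Y)$, the cycle $\zeta_c$ represents $\sum_{\sigma\in c}(g\times g)^![\Gamma_\sigma]$. Now apply 1 and Lemma \ref{lem:tame}.

3. Choose $Y$ good for both coverings. The map between the two schemes $\tilde Q_Y$ is \'etale along $s(Y)$, and it pulls $\zeta_c$ back to $\sum\zeta_{c_2}$.
\end{proof}

\begin{definition}\label{def:sw}
Choose $U'$ trivializing $\cF_1$. The \emph{Swan class of $\cF$ with support in $S$} is
\[
\Sw_S(\cF)=\sum_{c\ne1}\bigl(r-\TrB(c)\bigr)\,z(c)\in CH_0(S)\otimes E,
\]
where $c$ runs over the classes of $p$-elements of $G$.
\end{definition}

By Proposition \ref{prop:indep} this does not depend on $U'$. The description of $\zeta_c$ in the proof of part 2 shows that its image in $CH_0(X\setminus U)\otimes E$ is the naive Swan class of \cite[Definition 4.2.2]{KS}, recalled in \cite[\S3.2]{AS}.

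\section{Proof of the formula on the wild locus}\label{sec:A}

Let $G=G_m$ be the monodromy group of $\cF_m$, and let $U'$ be the corresponding covering. On $Q^\circ$ there is a tautological isomorphism $e:\pr_1^*\cF_m\to\pr_2^*\cF_m$. We index the $\Delta_c$ so that $e$ has trace $\Tr(c)$ on $\Delta_c$.

We first construct a class in $H_0(S)$ that makes sense also for singular $X$. Put $\Sigma'=\delta V\cup X'_S$. There is an exact sequence
\[
H^{-1}_{X'_V}(\bar\cH')\to H^0_{\Sigma'}(\bar\cH')\to H^0_{X'}(\bar\cH')\oplus H^0_{\delta V}(\tilde\cH)\to H^0_{X'_V}(\bar\cH').
\]
By (b) of \S\ref{ss:review}, there is a unique $\tilde\eta\in H^0_{\Sigma'}(\bar\cH')$ with image $(\eta,1\cup[\delta V])$.

Let $\kappa:\tilde Q_V\to Q_X$ be the open part over $L(V)$. A point of $P(X_0)$ whose first projection lies in $V$ has its second projection in $V$. Hence, by (a), the pull-back of $\bar\cH'$ to $Q_X$ is the extension by zero of $q^*\tilde\cH$. As $\tilde Q_V$ is normal, the map $x\mapsto\Tr(x\circ e)$ extends to $q^*\tilde j_*\cH_0\to\La$. So $\tilde\eta$ gives a class in $H^{2d}_\Sigma(Q_X,\kappa_!\La(d))$. We subtract $r$ times the class obtained from the constant sheaf, and call the result $\alpha$.

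On $\tilde Q_V$ we have
\begin{equation}\label{eq:alpha}
\alpha=\psi\cup q^*[\delta V].
\end{equation}
Here $\psi$ is a locally constant function on $q^{-1}(\delta V)$, with value $\Tr(c)-r$ on $\Delta_c$. It vanishes on $s(V)$. Since $q$ is \'etale along $s(V)$, purity gives $H^{2d-1}_{s(V)}(\La(d))=0$. Therefore $\alpha$ lifts uniquely to $H^{2d}_{\Sigma_0}(Q_X,\kappa_!\La(d))$, and we keep the name $\alpha$ for the lift. We obtain
\[
s^*\alpha\in H^{2d}_{S_0}(X_0,j_{V!}\La(d))=H^0_S(X,j_{V!}\cK_V).
\]
Let $C_S(\cF_m)\in H_0(S)$ be its image. The construction is compatible with reduction of $m$, and defines a class $C_S(\cF)$ with $E$-coefficients.

\begin{lemma}\label{lem:comp}
The image of $s^*\alpha$ in $H^0_S(X,j_{V!}\cK_V\otimes\delta^*Rg'_*\La)$ is $C^{\log,0}_{S,!}(j_!\cF_m)-r\,C^{\log,0}_{S,!}(j_!\La)$. In particular, $C_S(\cF)=C_S^{\log,00}(j_!\cF)$ if $X$ is smooth.
\end{lemma}

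\begin{proof}
Let $\tilde g$ be the inclusion of the complement of $\delta X$ in $(X\times X)'$, and put $\cN=R\tilde g_*\La$. By Lemma \ref{lem:acyc}.1, $\tilde\cH$ is \'etale locally along $\delta V$ a pull-back under the smooth map $\pr_2$. By relative purity, $\tilde\cH\otimes\cN$ has no cohomology with support in $\delta V$. So the image of $\tilde\eta$ in $H^0_{\Sigma'}(\bar\cH'\otimes\cN)$ comes from a unique class $\eta^{\rm loc}\in H^0_{X'_S}(\bar\cH'\otimes\cN)$. Under $\cN\to Rg'_*\La$, the class $\eta^{\rm loc}$ goes to a lift of $\eta$. This must be the lift in (c).

Write $\cN$ also for its pull-back to $Q_X$. It has no cohomology with support in $s(V)$, so
\[
H^{2d}_{\Sigma_0}(Q_X,\kappa_!\La(d)\otimes\cN)\to H^{2d}_{\Sigma}(Q_X,\kappa_!\La(d)\otimes\cN)
\]
is an isomorphism. The left group contains the image of $\alpha$. It also contains the class formed from $\eta^{\rm loc}$ in the way $\alpha$ was formed from $\tilde\eta$. These two classes agree in the right group, so they are equal. Finally apply $s^*$, which turns $x\mapsto\Tr(x\circ e)$ into the evaluation map of (a).
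\end{proof}

\begin{proposition}\label{prop:main}
For every good alteration,
\[
N\cdot C_S(\cF_m)=\sum_{c\ne1}\bigl(\Tr(c)-r\bigr)\,\cl\,\pi_*z_Y(c)
\]
in $H_0(S)$ with $\La$-coefficients.
\end{proposition}

\begin{proof}
Let $\Sigma_Y\subset Q_Y$ be the inverse image of $\Sigma_0$, and let $T\subset\Sigma_Y$ be the inverse image of the diagonal of $S$. Then $\Sigma_Y=\Theta_0\cup T$, and $T$ satisfies the hypothesis of Lemma \ref{lem:acyc}.2.

Since all $e_i$ are positive, the inverse image of $\tilde Q_V$ lies in $\tilde Q_Y$. Pulling back $\alpha$ and taking the cap product with the fundamental class of $\tilde Q_Y$, we get
\[
\alpha_Y\in H^{-2d}_{\Sigma_Y}(Q_Y,\iota_!\cK_{\tilde Q_Y}(-d)).
\]
By Lemma \ref{lem:acyc}.2, restriction to the complement of $T$ identifies this group with $H_{2d}(\Theta_0\setminus T)$.

We compute the restriction from \eqref{eq:alpha}. Over $V\times V$, the map $L(Y)\to L(V)$ is a map of smooth schemes. So the pull-back of $[\delta V]$ is the class of a $d$-cycle $\zeta_V$ on the inverse image of $\delta V$. We may choose $\zeta_V$ with restriction $\zeta$ to $W\times W$. The class $q^*\cl(\zeta_V)\cap[\tilde Q_Y]$ has degree $2d$ and is supported in dimension $d$. It is therefore the class of a cycle with coefficients in $\La$, and this cycle equals $q^*\zeta$ over $W\times W$.

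Multiply this cycle by $\psi$ and take the closure. We get a cycle
\[
\xi=\sum_{c\ne1}\bigl(\Tr(c)-r\bigr)\,\bar\zeta_c+\xi'
\]
on $\Theta_0$, where $\xi'$ lies over $B$. Since $\Theta_0$ is closed in $Q_Y$ and contained in $\tilde Q_Y$, the cycle $\xi$ has a class in the group containing $\alpha_Y$. The two classes agree outside $T$. Hence $\alpha_Y=\cl(\xi)$.

Now restrict to $M$ and pull back by $s$. This gives
\[
\pi^*(s^*\alpha)\cap[Y]=\cl(s^!\xi)\quad\text{in }H_0(\pi^{-1}S).
\]
By Lemma \ref{lem:bdry}, $s^!\xi'=0$. The projection formula for $\pi$ completes the proof.
\end{proof}

\begin{theorem}[the localized Abbes--Saito formula on the wild locus]\label{thm:A}
In the situation of \S\ref{ss:review}, we have
\[
C_S(\cF)=-\cl\,\Sw_S(\cF)\quad\text{in }H^0_S(X,\cK_X).
\]
\end{theorem}

\begin{proof}
Choose $Y$ so that $\cF_1$ is constant on $W$. The monodromy of $\cF$ on $W$ is then a pro-$\ell$ group. So this one alteration is good for all $m$.

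Write $\zeta=\sum n_a[\Gamma_a]$. Let $\Gamma_a^\nu$ be the normalization of the closure of $\Gamma_a$ in $L(Y)$. For a connected component $F$ of $\Gamma_a^\nu\times_{L(Y)}Y$, let $z_F$ be the part of $n_a\delta^![\Gamma_a^\nu]$ on $F$. There are finitely many $F$, and they do not depend on $m$.

For each $m$, the section $s$ embeds $F$ in the normal scheme $\Gamma_a^\nu\times_{L(Y)}M$. So $F$ lies in exactly one irreducible component of that scheme. The generic point of this component lies over $\Delta_c$ for a unique class $c=c_m(F)$ of $G_m$. As $M\to L(Y)$ is \'etale,
\[
z_Y(c)=\sum_{c_m(F)=c}z_F\qquad(c\ne1).
\]
The $c_m(F)$ are compatible, and define a conjugacy class $c(F)$ of the monodromy group $\varprojlim G_m$. If $c(F)\ne1$, then $F$ lies over $S$. Proposition \ref{prop:main}, for all $m$, gives
\begin{equation}\label{eq:lim}
N\cdot C_S(\cF)=\cl\sum_{c(F)\ne1}\bigl(\Tr(c(F))-r\bigr)\,\pi_*z_F.
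\end{equation}

For large $m$, distinct classes among $1$ and the $c(F)$ have distinct images in $G_m$. Let $c\neq1$ be one of them. The terms with $c(F)=c$ then contribute $N(\Tr(c)-r)\,z(c_m)$ for all large $m$, where $c_m$ is the image of $c$.

Suppose that this contribution is non-zero. By Proposition \ref{prop:indep}.2, every $c_m$ consists of $p$-elements. The kernel of the map to $G_1$ is pro-$\ell$, so the elements of $c$ have finite $p$-power order. Hence $\Tr(c)=\TrB(c_m)$. The right side of \eqref{eq:lim} is therefore $-N\,\cl\,\Sw_S(\cF)$, computed with the group $G_m$.
\end{proof}

\begin{corollary}\label{cor:A}
Assume that $X$ is smooth.

1. We have $C_S^{\log,00}(j_!\cF)=-\cl\,\Sw_S(\cF)$ in $H^0_S(X,\cK_X)$.

2. Formula \eqref{eq:old} holds without resolution of singularities.

3. The image of $C_S^{\log,00}(j_!\cF)$ in $H^0_{X\setminus U}(X,\cK_X)$ is $C^{00}_{X\setminus U}(j_!\cF)$.
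\end{corollary}

\begin{proof}
Assertion 1 follows from Theorem \ref{thm:A} and Lemma \ref{lem:comp}. Assertion 2 is the case $V=U$ with the empty family of divisors. Assertion 3 follows from 1 and 2, because $\Sw_S(\cF)$ maps to $\Sw^{\rm naive}(\cF)$.
\end{proof}

\section{The localized formula for nearby cycles}

\subsection{The Swan class of a degeneration}

Let $R$ be a complete discrete valuation ring, of equal or mixed characteristic, with algebraically closed residue field $k$, fraction field $K$ and uniformizer $\varpi$. Let $X$ be integral, flat and proper over $R$. Let $j:U\to X_K$ be a dense open subscheme, smooth and geometrically connected of dimension $d$. Let $\cF$ be any smooth $E$-sheaf on $U$, and let $Z\subset X_k$ be any closed subset. The geometric nearby cycles $R\Psi$ are unchanged by finite extensions of $K$, which we make freely.

Choose a geometrically connected Galois covering $U'\to U$ with group $G$ that trivializes $\cF_1$. Choose a modification $X_0\to X$, an isomorphism over $U$, on which the inverse images of $Z$ and of the closure of $X_K\setminus U$ are the supports of effective Cartier divisors $\Phi$ and $A$. Let $X_1$ be the normalization of $X_0$ in $U'$.

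By \cite[Theorem 6.5]{dJ}, after extending $K$ there is an alteration $g:Y\to X_1$ such that $W=g^{-1}(U')$ is the complement of a horizontal divisor $B_h$ in $Y_K$ and $(Y,B_h+Y_k)$ is a strictly semistable pair. We call such an alteration \emph{adapted to $Z$}. Let $\pi:Y\to X$ be the composite, and put $N=[W:U]$.

Index the components $B_i$ of $B_h+Y_k$ by $I_h\sqcup I_Z\sqcup I_O$. The three sets correspond to the horizontal components, the vertical components over $Z$, and the remaining vertical components. Put
\[
Y_Z=\sum_{I_Z}B_i,\qquad Y_O=\sum_{I_O}B_i,\qquad O=Y_k\setminus Y_Z.
\]
The support of $Y_Z$ is $\pi^{-1}(Z)$.

Choose local equations so that the product of the vertical ones is $\varpi$. Define $\cP\to Y\times_RY$ by adjoining variables $u_i$ subject to
\begin{equation}\label{eq:P}
t_i=u_it_i'\ \ (i\in I_h\cup I_Z),\qquad t_i'=u_it_i\ \ (i\in I_O),\qquad \prod_{I_Z}u_i=\prod_{I_O}u_i.
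\end{equation}
The locus $L\subset\cP$ where all $u_i$ are invertible is the log product over $R$, and it does not depend on $Z$. It is smooth of relative dimension $d$ over $Y$, and the log diagonal $\delta:Y\to L$ is a section.

For $\sigma\in G$, choose a $d$-cycle $\zeta_\sigma$ on $(g\times g)^{-1}(\Gamma_\sigma)\subset W\times_KW$ representing $(g\times g)^![\Gamma_\sigma]$. Its closure $\bar\zeta_\sigma$ in $L$ has dimension $d+1$.

\begin{definition}
The \emph{Swan $1$-cycle class} of $\cF$ on $Y$ is
\[
\Sw_Y(\cF)=\frac1N\sum_\sigma\bigl(r-\TrB(\sigma)\bigr)\,\delta^![\bar\zeta_\sigma]\in CH_1(Y)\otimes E,
\]
where $\sigma$ runs over the $p$-elements of $G$ other than $1$.
\end{definition}

\subsection{A trace formula and the main theorem}

Let $P\subset\cP$ be the closed subscheme $\pr_1^{-1}(Y_O)$. Let $\rho:P\to Y_k\times Y_k$ be the projection, and let $\iota:L_O=L\cap P\to P$ be the inclusion.

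\begin{lemma}\label{lem:acyc2}
If $T\subset P$ is the inverse image of a closed subset of $Y_k\times Y_k$ on which $\pr_2$ takes values in $Y_Z\cup B_h$, then $H^*_T(P,\iota_!\cK_{L_O})=0$.
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:acyc}, we must show that $R\Gamma_c(\rho^{-1}(x,y),R\iota_*\La)=0$ when $y\in B_a$ for some $a\in I_Z\cup I_h$. We may assume that the fibre is non-empty.

By smooth base change we pass to the model $\mathbf P$ over $\mathbf A^{J_x}\times\mathbf A^{J_y}$ that is defined by \eqref{eq:P} and $\prod_{I_O}t_i=0$, and to its fibre $\mathbf P_0$ over the origin. As before, components that do not pass through the point have the equation $1$. By \eqref{eq:P}, $a\in J_x\cap J_y$. Since $x\in Y_O$, there is an index $a'\in I_O\cap J_x$, and it lies in $J_y$ by \eqref{eq:P}.

If $a\in I_h$, let $\lambda\in\mathbf A^1$ multiply $u_a$ and $t_a$ by $\lambda$. If $a\in I_Z$, let it multiply $u_a$, $t_a$, $u_{a'}$ and $t'_{a'}$ by $\lambda$. In both cases the equations are preserved, $R\iota_*\La$ is equivariant, and the fixed locus lies in $\{u_a=0\}$. The relations $t_a=u_at_a'$ and $t'_{a'}=u_{a'}t_{a'}$ show that $\mathbf P_0$ is a union of fibres of the contraction. We conclude by \eqref{eq:contr}.
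\end{proof}

Let $O_1$ be the complement of the inverse image of $Z$ in the special fibre of $X_1$. Let $j_1$ be the inclusion of $U'$ in the generic fibre of $X_1$, and put
\[
\tau(\sigma)=\sum_i(-1)^i\,\Tr\bigl(\sigma,H^i_c(O_1,R\Psi j_{1!}\mathbb Q_\ell)\bigr).
\]

\begin{proposition}\label{prop:trace}
For every $\sigma\in G$,
\[
[W:U']\,\tau(\sigma)=\deg\bigl(Y_O\cdot\delta^![\bar\zeta_\sigma]\bigr).
\]
\end{proposition}

\begin{proof}
We prove the equality modulo $\ell^m$ for every $m$.

\emph{Step 1: the left side as a cohomological intersection.}
Let $\kappa:O\to Y_k$ and $j_W:W\to Y_K$ be the inclusions. Put
\[
\cA_K=(j_{W!}\La\boxtimes Rj_{W*}\La)(d)[2d],\qquad
\cA=R(1\times\kappa)_*(\kappa\times1)_!\bigl(R\Psi\cA_K|_{O\times O}\bigr).
\]
Nearby cycles commute with external products and with duality \cite[\S4]{I2}. Together with the K\"unneth formula for $R\kappa_*$, this gives $\cA=\mathcal G\boxtimes\mathbf D\mathcal G$, where $\mathcal G=\kappa_!\kappa^*R\Psi j_{W!}\La$.

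Let $\Theta=Y\times_{X_0}Y$. The cycle $\zeta_\sigma$ defines a class in $H^0_{\Theta_K}(\cA_K)$. We specialize it and restrict it to $O\times O$. Since $\Theta_k\cap(Y_k\times O)\subset O\times O$, the result extends uniquely to a class
\[
\alpha\in H^0_{\Theta_k}(Y_k\times Y_k,\cA).
\]
Pull-back to the diagonal and evaluation send $\alpha$ to a class in $H^{2d}_c(O,R\Psi j_{W!}\La(d))$. Write $\deg\alpha$ for the degree of that class.

The same construction for $X_1$ and $\Gamma_\sigma$ gives the characteristic class of the correspondence $\sigma$. Its degree is $\tau(\sigma)$, by the Lefschetz--Verdier formula \cite[III, 4.4]{SGA5}. Each step commutes with pull-back by $g$, and this pull-back multiplies degrees by $[W:U']$. Thus $\deg\alpha=[W:U']\,\tau(\sigma)$.

\emph{Step 2: pull-back to $P$.}
For a strictly semistable pair, $R\Psi j_{W!}\La$ vanishes on $B_h$. So $\rho^*\cA$ is the extension by zero of its restriction to the open set
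\[
L^\circ=\pr_1^{-1}(O\setminus B_h)\subset P.
\]
By \eqref{eq:P}, $L^\circ$ is contained in $L_O$, and it is open in $L_k$. On $L^\circ$ we have the base change map to the nearby cycles of $L$, followed by the specialization map $R\Psi\cK_{L_K}\to\cK_{L_k}$ \cite[\S1.3]{Va}. Together they define
\begin{equation}\label{eq:map}
\rho^*\cA\to\iota_!\cK_{L_O}(-d)[-2d].
\end{equation}
Let $\alpha_P\in H^{-2d}_{\rho^{-1}\Theta_k}(P,\iota_!\cK_{L_O}(-d))$ be the image of $\alpha$.

\emph{Step 3: $\alpha_P$ is a cycle class.}
We claim that the closure of the support of $\zeta_\sigma$ in $\cP$ is contained in $L$. On this closure the two pull-backs of $\Phi$ agree. As in \eqref{eq:theta}, the $u_i$ with $i\in I_Z$ are therefore units. By the last equation of \eqref{eq:P}, so are the $u_i$ with $i\in I_O$. The two pull-backs of $A$ also agree, so the $u_i$ with $i\in I_h$ are units. This proves the claim.

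Consequently the $d$-cycle $Y_O\cdot\bar\zeta_\sigma$ on $L_O$ is closed in $P$, and it has a class in the group containing $\alpha_P$. By Lemma \ref{lem:acyc2}, to compare the two classes we may restrict to the locus $\pr_2\notin Y_Z\cup B_h$.

On $\rho^{-1}\Theta_k$ we then also have $\pr_1\notin Y_Z$. Near such points, $\cP$ is the log product for the vertical components alone. It is strictly semistable with horizontal boundary $\pr_1^{-1}(B_h)$, and $P$ is its special fibre. There the map \eqref{eq:map} factors through the nearby cycles on $\cP$ of the pull-back of $\cA_K$, because these too vanish outside $L^\circ$. So on this locus $\alpha_P$ is the specialization of the class of $\zeta_\sigma$. That is the class of $\mathrm{div}(\varpi)\cdot\bar\zeta_\sigma=Y_O\cdot\bar\zeta_\sigma$. We have shown that
\[
\alpha_P=\cl(Y_O\cdot\bar\zeta_\sigma).
\]

\emph{Step 4: pull-back to the diagonal.}
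Since $L_O\to Y_O$ is smooth of relative dimension $d$, we have $\delta^*\cK_{L_O}(-d)[-2d]=\cK_{Y_O}$. Under this identification, $\delta^*$ acts on cycle classes as the Gysin map $\delta^!$.

The pull-back of \eqref{eq:map} by $\delta$ is the evaluation map. Indeed, its source is an extension by zero from $O\setminus B_h$, and on that open set the assertion is the compatibility of specialization with smooth pull-back. Hence
\[
\deg\alpha=\deg\delta^!(Y_O\cdot\bar\zeta_\sigma)=\deg\bigl(Y_O\cdot\delta^![\bar\zeta_\sigma]\bigr).\qedhere
\]
\end{proof}

\begin{theorem}[the localized Abbes--Saito formula for nearby cycles]\label{thm:B}
For every closed subset $Z\subset X_k$ and every alteration adapted to $Z$,
\[
C\bigl((R\Psi j_!\cF)|_Z\bigr)-r\,C\bigl((R\Psi j_!E)|_Z\bigr)=-\cl\,\pi_*\bigl(Y_Z\cdot\Sw_Y(\cF)\bigr)
\]
in $H^0(Z,\cK_Z)$. Moreover, for $O_X=X_k\setminus Z$,
\begin{equation}\label{eq:open}
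\chi_c(O_X,R\Psi j_!\cF)-r\,\chi_c(O_X,R\Psi j_!E)=-\deg\bigl(Y_O\cdot\Sw_Y(\cF)\bigr).
\end{equation}
\end{theorem}

\begin{proof}
We first prove \eqref{eq:open}. By Proposition \ref{prop:trace} the character $\tau$ is rational valued, so $\tau(\sigma)=\tau(\sigma^{-1})$.

The proof of Lemma \ref{lem:tame} applies unchanged over $R$, with $\bar T$ flat and proper over $R$. So if $\sigma$ is not a $p$-element, there is an adapted alteration for which $\bar\zeta_\sigma$ misses the diagonal. Proposition \ref{prop:trace} for that alteration gives $\tau(\sigma)=0$.

The functor $R\Gamma_c(O_X,R\Psi j_!(-))$ has finite cohomological amplitude, and it commutes with tensor products by constant complexes. The direct image of $\mathbb Z_\ell$ from $U'$ is locally free of rank one over $\mathbb Z_\ell[G]$. Hence the functor takes it to a perfect complex of $\mathbb Z_\ell[G]$-modules, whose character is $\tau$. Euler characteristics are unchanged by reduction modulo the maximal ideal of $\mathcal O$. Brauer theory, as in \cite{I1,Vi}, therefore gives
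\[
\chi_c(O_X,R\Psi j_!\cF)=\frac1{|G|}\sum_\sigma\TrB(\sigma)\,\tau(\sigma).
\]
The sum is over the elements of order prime to $\ell$, and only the $p$-elements contribute. Subtract $r$ times the same formula for the constant sheaf, and substitute Proposition \ref{prop:trace}. Since $N=|G|\,[W:U']$, we obtain \eqref{eq:open}.

For the first formula, note that $H^0(Z,\cK_Z)$ is identified, by degrees, with one copy of $E$ for each connected component of $Z$. The degree of a characteristic class is the Euler characteristic. The alteration is adapted to each connected component of $Z$, and also to the empty set. So we may assume that $Z$ is connected. It then suffices to subtract \eqref{eq:open} for $Z$ from \eqref{eq:open} for the empty set.
\end{proof}

\begin{corollary}\label{cor:B}
Let $x\in X_k$ be a closed point, and let $Y$ be adapted to $\{x\}$. Then
\[
\chi\bigl((R\Psi j_!\cF)_x\bigr)=r\,\chi\bigl((R\Psi j_!E)_x\bigr)-\deg\bigl(Y_{\{x\}}\cdot\Sw_Y(\cF)\bigr).
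\]
If $X$ is smooth over $R$ at $x$ and the closure of $X_K\setminus U$ does not contain $x$, the first term on the right is $r$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:B} with $Z=\{x\}$. The last assertion is the local acyclicity of smooth morphisms.
\end{proof}

\begin{remark}
The two theorems combine into a single formula that extends \eqref{eq:old} to degenerations. Suppose that the geometric generic fibre is as in \S\ref{ss:review}, and that $Z$ contains the reduction of $S$. Let $\mathrm{sp}$ denote specialization, and put
\[
C^{00}_Z=\mathrm{sp}\,C_S(\cF)-C\bigl((R\Psi j_!\cF)|_Z\bigr)+r\,C\bigl((R\Psi j_!E)|_Z\bigr)\in H_0(Z).
\]
Characteristic classes are additive and commute with specialization \cite{SGA5,Va}. So $C^{00}_Z$ localizes on $Z$ the difference of characteristic classes attached to the extension by zero of the nearby cycles from $X_k\setminus Z$. Theorems \ref{thm:A} and \ref{thm:B} give
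\[
C^{00}_Z=-\cl\Bigl(\mathrm{sp}\,\Sw_S(\cF)-\pi_*\bigl(Y_Z\cdot\Sw_Y(\cF)\bigr)\Bigr).
\]
For a constant family with $Z=S$, the nearby cycles vanish on $Z$, and we recover Theorem \ref{thm:A} over $k$.
\end{remark}

\begin{thebibliography}{SGA5}
\bibitem[AS]{AS} A.~Abbes and T.~Saito, \emph{The characteristic class and ramification of an $\ell$-adic \'etale sheaf}, Invent. Math. 168 (2007).
\bibitem[BXY]{BXY} K.~Bao, J.~Xiong and E.~Yang, \emph{Characteristic cycles and non-acyclicity classes for constructible \'etale sheaves}, arXiv:2610.25732.
\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Hu]{Hu} H.~Hu, \emph{Refined characteristic class and conductor formula}, arXiv:1408.6254.
\bibitem[Hub]{Hub} R.~Huber, \emph{Swan representations associated with rigid analytic curves}, J. reine angew. Math. 537 (2001).
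\bibitem[I1]{I1} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).
\bibitem[I2]{I2} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[K]{K} K.~Kato, \emph{Vanishing cycles, ramification of valuations, and class field theory}, Duke Math. J. 55 (1987).
\bibitem[KS1]{KS1} K.~Kato and T.~Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES 100 (2004).
\bibitem[KS]{KS} K.~Kato and T.~Saito, \emph{Ramification theory for varieties over a perfect field}, Ann. of Math. 168 (2008).
\bibitem[M]{M} Y.~Mieda, \emph{Lefschetz trace formula for open adic spaces}, arXiv:1011.1720.
\bibitem[OL]{OL} \emph{Open Lefschetz formula with coefficients for rigid spaces}, arXiv:2612.36460.
\bibitem[SGA5]{SGA5} A.~Grothendieck et al., \emph{Cohomologie $\ell$-adique et fonctions $L$}, Lecture Notes in Math. 589, Springer, 1977.
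\bibitem[SXY]{SXY} T.~Saito, J.~Xiong and E.~Yang, \emph{Singular supports, characteristic cycles, and microlocalization of constructible sheaves}, arXiv:2609.06625.
\bibitem[Ts]{Ts} T.~Tsushima, \emph{On localizations of the characteristic classes of $\ell$-adic sheaves and conductor formula in characteristic $p>0$}, arXiv:0905.1753.
\bibitem[Ts2]{Ts2} T.~Tsushima, \emph{On localizations of characteristic classes of $\ell$-adic sheaves of rank 1}, arXiv:0905.2198.
\bibitem[Va]{Va} Y.~Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007).
\bibitem[Vi]{Vi} I.~Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. 13 (2004).
\bibitem[YZ]{YZ} E.~Yang and Y.~Zhao, \emph{Cohomological Milnor formula and Saito's conjecture on characteristic classes}, Invent. Math. 240 (2025).
\end{thebibliography}

\end{document}
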